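\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathcal Z}
\newcommand{\OO}{\mathcal O_\infty}
\newcommand{\K}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\M}{\mathcal M}
\newcommand{\sK}{\mathscr K}
\newcommand{\sF}{\mathscr F}
\newcommand{\sE}{\mathscr E}
\newcommand{\sG}{\mathscr G}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ped}{Ped}

\begin{document}

\title{A Dixmier-Douady theory for classifiable $C^*$-algebras}
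\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to stable isomorphism the separable nuclear $\ZZ$-stable $C^*$-algebras whose primitive spectrum $X$ is Hausdorff and whose ideals satisfy the UCT. These are continuous fields over $X$ with simple fibers. They need not be locally trivial, $X$ may be infinite dimensional, and stably finite and purely infinite fibers may occur in the same field. The invariant consists of the K-theory sheaf, the cone of traces, and a map of sheaves of spectra which pairs the two. A $KK_X$-equivalence and an isomorphism of trace cones that are compatible on each fiber come from an isomorphism of fields if and only if a single class in an $\Ext^1$-group of sheaves vanishes. This class is zero when the $K_1$-groups of the fibers are torsion, but not in general.\\[3mm]
{\it MSC:} 46L35, 46L80, 46M20
\end{abstract}

\maketitle

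\section{Introduction}

Let $X$ be a second countable locally compact Hausdorff space. A separable $C^*$-algebra with primitive spectrum $X$ is the same thing as a separable continuous field over $X$ with nonzero simple fibers. The classification of such fields began with Dixmier and Douady \cite{DD}, who attached a complete invariant in $H^3(X,\Z)$ to each locally trivial field whose fiber is the algebra $\K$ of compact operators. Dadarlat and Pennig \cite{DP1} replaced $\K$ by $D\otimes\K$, with $D$ strongly self-absorbing, and $H^3(X,\Z)$ by a generalized cohomology group. In \cite{DP2} they described the associated Brauer group for all known $D$. Their theory rests on two restrictions: the fiber is very special, and the field is locally trivial.

For purely infinite fibers neither restriction is needed. By Kirchberg's theorem \cite{Kir}, \cite{Gab}, stable nuclear $\OO$-stable fields with simple fibers are classified by the parametrized theory $KK_X$; see \cite{Da1}, \cite{Da2} for consequences over finite dimensional spaces. On the stably finite side the fibers themselves are classified, provided that they are nuclear, absorb the Jiang-Su algebra $\ZZ$ and satisfy the Universal Coefficient Theorem (UCT) \cite{GLN}, \cite{EGLN}, \cite{TWW}, \cite{GL}, \cite{CGSTW}. We call such simple separable algebras \emph{classifiable}. The earlier results known to us for fields of finite classifiable algebras require strongly self-absorbing fibers \cite{DW2}, \cite{DP1}, a special base such as the interval \cite{DEN}, or an inductive limit decomposition.

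In this paper we remove both restrictions. Let $\sF(X)$ be the class of separable nuclear $\ZZ$-stable continuous fields over $X$ with nonzero simple fibers. To $A\in\sF(X)$ we attach a sheaf of $KU$-modules $\sK_A$ whose stalks are the K-theory spectra of the fibers, the cone $T(A)$ of compactly supported traces, and a map
\[
\rho_A\colon \sK_A\to KU(\Aff_A),
\]
where $\Aff_A$ is the sheaf of continuous linear functions on $T(A)$. We show that $(\sK_A,T(A),\rho_A)$ is a complete invariant for the stable fields in $\sF(X)$ whose ideals satisfy the UCT, and that every isomorphism of invariants lifts, see Theorem~\ref{thm:main}. For unital fields one adds the class of the unit, see Corollary~\ref{cor:unital}. If $X$ is finite dimensional, then $\ZZ$-stability and the UCT pass from the fibers to the field and its ideals \cite[Thm.~4.6]{HRW}, \cite[Thm.~1.4]{Da2}. In that case the theorem classifies, up to stable isomorphism, \emph{all} separable continuous fields with classifiable fibers. We do not determine the range of the invariant.

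The map $\rho_A$ carries more information than the pairings of $K_0$ with traces on the fibers. A $KK_X$-equivalence $\kappa$ and an isomorphism of trace cones $\gamma$ which respect these pairings have a secondary characteristic class
\[
o(\kappa,\gamma)\in\Ext^1(\pi_1\sK_A,\Aff_B),
\]
and this is the only obstruction to lifting $(\kappa,\gamma)$. It vanishes for locally trivial fields and for fibers with torsion $K_1$, see Corollary~\ref{cor:vanish}. In particular we classify fields of stabilized strongly self-absorbing algebras whose fiber varies from point to point, see Corollary~\ref{cor:ssa}. Example~\ref{ex:phase} gives a continuum of non-isomorphic fields which only the secondary class distinguishes. It is built from determinants, whose relevance for non-simple algebras was shown by Gong, Jiang and Li \cite{GJL}.

The proof follows the trace-kernel method of Schafhauser \cite{Sch1} and Carri\'on, Gabe, Schafhauser, Tikuisis and White \cite{CGSTW}, and uses the classification of tracially complete algebras \cite{TC}. The passage from a homomorphism to an isomorphism is modelled on \cite{Sch2}. Three further steps are needed for fields. The first is a version over $X$ of the absorption theorem of Elliott and Kucerovsky \cite{EK}; for finite spaces see \cite{GR}. The second is an existence argument in which a homotopy inside the tracial completion makes an asymptotic morphism invariant under reparametrization. This replaces the multicoefficient theorem used in the simple case. The third glues an isomorphism over the finite fibers to one supplied by Kirchberg's theorem. None of these steps uses the UCT or a bound on the dimension of $X$.

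\section{Background and main result}

For a $C_0(X)$-algebra $N$ we write $N(U)=C_0(U)N$ if $U$ is open, $N(K)=N/N(X\setminus K)$ if $K$ is closed, and $N(x)$ for the fiber at $x$. The functions $x\mapsto\|n(x)\|$ are upper semicontinuous, and $N$ is a continuous field if they are continuous. Homomorphisms of $C_0(X)$-algebras are always $C_0(X)$-linear. We write $N^\dagger$ for $N$ with a new unit adjoined and $\M(N)$ for the multiplier algebra. The property of $\ZZ$-stability passes to hereditary subalgebras, quotients and extensions \cite{TW}. We identify a separable $\ZZ$-stable algebra $N$ with $N\otimes\ZZ$ by an isomorphism approximately unitarily equivalent to $n\mapsto n\otimes1$. Such an isomorphism is $C_0(X)$-linear and preserves traces.

Let us recall the following facts about the groups $KK_X(A,N)$ of \cite{Kas}, for a separable nuclear continuous field $A$. We write Kasparov products as compositions.
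\begin{itemize}
\item[(K1)] Extensions of $C_0(X)$-algebras with quotient $A$ have $C_0(X)$-linear completely positive splittings, and $KK_X(A,N)$ agrees with the E-theory group $E_X(A,N)$ \cite{Bau}, \cite{PT}. So $KK_X(A,-)$ has a six-term sequence for every extension.
\item[(K2)] The usual pictures of $KK$-theory \cite[\S\S17--18]{Bla} hold with $C_0(X)$-linear representations; see also \cite[\S12]{Gab}. A cycle of class zero becomes operator homotopic to a degenerate one after a degenerate cycle is added. If $I$ is stable, each element of $KK_X(A,I)$ is the class $[\eta_+,\eta_-]$ of two homomorphisms $A\to\M(I)$ that agree modulo $I$. A Busby map $A\to\M(I)/I$ of class zero in $KK^1_X(A,I)$ lifts to a homomorphism after a liftable Busby map is added.
\end{itemize}
For non-separable $N$ we define $KK_X(A,N)$ and $E_X(A,N)$ as direct limits over the separable $C_0(X)$-subalgebras of $N$.

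Let $A\in\sF(X)$. For compact $K\subset X$ let $T_K(A)$ be the cone of densely defined lower semicontinuous traces on $A(K)$, with the topology of pointwise convergence on the Pedersen ideal. Its elements are the positive tracial functionals on $\Ped(A(K))$. It has a compact base and is unchanged on passing to a full hereditary subalgebra \cite[5.6.7]{Ped}, \cite{ERS}. We view these traces as traces on $A$ and set $T(A)=\bigcup_KT_K(A)$. A function $f\in C_b(X)_+$ acts by $(f\tau)(a)=\tau(fa)$.

An \emph{isomorphism over $X$} is an additive bijection $\gamma\colon T(B)\to T(A)$ which commutes with this action and maps each $T_K(B)$ homeomorphically onto $T_K(A)$. Let $\Aff_A(U)$ be the space of additive, positively homogeneous real functions on $\bigcup_{K\subset U}T_K(A)$ that are continuous on each $T_K(A)$. Partitions of unity show that $\Aff_A$ is a sheaf of modules over the continuous real functions on $X$.

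\begin{lemma}\label{lem:F}
The set $F=\{x: T_{\{x\}}(A)\neq0\}$ is closed, $T(A)=T(A(F))$, and $A(X\setminus F)$ is $\OO$-stable.
\end{lemma}

\begin{proof}
Since the cones $T_K(A)$ have compact bases, $F$ is closed. If $\tau$ spans an extreme ray of $T_K(A)$, then each $f\tau$ is a multiple of $\tau$, so $\tau$ factors through a fiber. Hence $T_K(A)=T_{K\cap F}(A)$. Suppose that a lower semicontinuous trace $\tau$ on $A(X\setminus F)$ takes a finite nonzero value. Then it is nonzero and densely defined on some ideal $A(W)$ with $W\cap F=\emptyset$. For a suitable $f\in C_c(W)_+$ the trace $f\tau$ is a nonzero element of $T(A)$ supported off $F$, which is impossible. So $A(X\setminus F)$ is traceless, and it is $\OO$-stable by \cite[Thm.~5.2]{Ro2}.
\end{proof}

\begin{definition}
Let $A\in\sF(X)$ be stable. A \emph{core} of $A$ is a full hereditary subalgebra $A_0\subset A(F)$ such that no fiber of $A_0$ over $F$ is unital and the \emph{norm function} $\tau\mapsto\|\tau|_{A_0}\|$ is finite and belongs to $\Aff_A(X)$. Put $\|a\|_2=\sup\tau(a^*a)^{1/2}$, where $\tau$ runs over the traces of norm at most one on $A_0$. Let $\widehat A_0$ be the $C^*$-algebra of bounded $\|\cdot\|_2$-Cauchy sequences in $A_0$ modulo the $\|\cdot\|_2$-null ones. The \emph{tracial completion} of $A_0$ is $A_0^\tr=C_0(X)\widehat A_0$.
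\end{definition}

Every $\tau\in T(A)$ extends to $A_0^\tr$ by continuity. The middle arrow in $A\to A(F)\leftarrow A_0\to A_0^\tr$ is a $KK_X$-equivalence, so these maps define a class
\[
\iota_A\in KK_X(A,A_0^\tr).
\]
We will also use the unital $\ZZ$-stable algebra $A_0^+=A_0^\dagger\otimes\ZZ$. It contains $A_0=A_0\otimes\ZZ$ as an ideal, and its tracial states correspond to the traces of norm at most one on $A_0$.

\begin{lemma}\label{lem:cores}
Let $A,B\in\sF(X)$ be stable and let $\gamma\colon T(B)\to T(A)$ be an isomorphism over $X$. There are cores $A_0$, $B_0$ and an isomorphism $\theta\colon A_0^\tr\to B_0^\tr$ with $\tau\circ\theta=\gamma(\tau)$ for all $\tau\in T(B)$.
\end{lemma}

\begin{proof}
The set $F$ is the same for $A$ and $B$, and we may assume $F=X$. A partition of unity gives a strictly positive $\xi\in\Aff_A(X)$. We first show that every such $\xi$ is the norm function of a core.

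For compact $K$, the functions $\tau\mapsto\tau(e)$ with $e\in\Ped(A)_+$ are dense among the positive continuous linear functions on $T_K(A)$. Indeed, a separating functional would have the form $\tau_1-\tau_2$ and be positive on $\Ped(A)_+$, and so it would lie in $T_K(A)$. By successive approximation $\xi(\tau)=\sum_n\tau(e_n)$ on $T_K(A)$, with all summands strictly positive. Multiplying by a partition of unity and splitting the summands, we get positive contractions $e_m$ with $\xi(\tau)=\sum_m\tau(e_m)$ on $T(A)$, infinitely many of which are nonzero in each fiber. Let $z\in\ZZ$ be a positive contraction with Lebesgue spectral measure \cite[Thm.~2.1]{Ro2} and put
\[
a=\bigoplus\nolimits_m2^{-m}(e_m\otimes1-1\otimes z)_+\in A\otimes\ZZ\otimes\K\cong A.
\]
The rank $d_\tau(a)=\lim_n\tau(a^{1/n})$ equals $\sum_m\tau(e_m)=\xi(\tau)$, and the spectrum of each $a(x)$ accumulates at $0$. So $A_0=\overline{aAa}$ is a core with norm function $\xi$. Choose $B_0$ with norm function $\xi\circ\gamma$.

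The formula $\gamma(\tau)(fa)=\gamma(f\tau)(a)$, $f\in C_c(X)_+$, extends $\gamma$ to an affine homeomorphism between the tracial state spaces of $B_0^+$ and $A_0^+$. For unital separable nuclear $\ZZ$-stable algebras, any such homeomorphism is induced by an isomorphism of the uniform tracial completions \cite[Thms.~A, C, D]{TC}. Call it $\Theta\colon N_A\to N_B$.

Let $(u_n)$ be an increasing approximate unit of $A_0$ and let $f\in C_c(X)_+$. By Dini's theorem $\tau(fu_n)\to\|f\tau\|$ uniformly on traces of norm at most one. So $fu_n$ converges in $\|\cdot\|_2$ to a central element $\tilde f$ of $N_A$, which lies in the ideal $\widehat A_0$ and acts on it as $f$. Hence $A_0^\tr$ is the ideal of $N_A$ generated by the elements $\tilde f$, and likewise for $B$. The central element $c=\Theta(\tilde f)-\tilde f$ vanishes under all $\|\cdot\|_2$-continuous traces. Testing with the traces $\tau(c_\pm\,\cdot\,)$ gives $c=0$. Thus $\Theta$ restricts to the desired $\theta$.
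\end{proof}

\begin{lemma}\label{lem:Ktr}
For compact $K\subset X$ we have $K_1(A_0^\tr(K))=0$, and the traces identify $K_0(A_0^\tr(K))$ with the group of germs along $K$ of sections of $\Aff_A$.
\end{lemma}

\begin{proof}
We may assume $F=X$. For compact $L$ let $N_L$ be the uniform tracial completion of $A_0(L)$ with respect to its compact simplex $\Delta$ of tracial states. There is a restriction map $A_0^\tr(L)\to N_L$. If $L$ is a neighborhood of $K$, multiplication by a function supported in the interior of $L$ and equal to $1$ on $K$ defines a homomorphism $N_L\to A_0^\tr(K)$. These maps show that $A_0^\tr(K)=\varinjlim N_L$. It suffices to prove that $N=N_L$ has $K_0(N)=\Aff(\Delta)$ and $K_1(N)=0$.

We use the following properties of $N$. It is isomorphic to $M_n(N)$ as a tracially complete algebra, unitary equivalence and subequivalence of its projections are determined by $\Delta$, and every continuous affine map $\Delta\to[0,1]$ is the trace of a projection \cite[Thms.~C, D and \S7]{TC}. This computes $K_0(N)$. Moreover $N$ has real rank zero \cite[Thm.~A]{ET}, and the unitaries $e^{ih}$ with $\|h\|\le\pi$ are $\|\cdot\|_2$-dense in its unitary group \cite[Prop.~2.1]{CETW}.

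Let $u\in N$ be a unitary and let $p$ be a projection of constant trace $1/4$. Write $u=e^{ih}v$ with $\|v-1\|_2\le1/20$, and put $c=(|v-1|-1/10)_+$. Choose a projection $e\in\overline{cNc}$ with $\|c(1-e)\|\le1/10$. All traces of $e$ are at most $1/4$, and $\|v-(eve+1-e)\|\le2/5$. Taking a polar decomposition and moving $e$ under $p$, we get
\[
u=e^{ih}e^{ik}\,w^*(u'+1-p)w
\]
with $\|h\|,\|k\|\le\pi$ and unitaries $w\in N$, $u'\in pNp$. Since $pNp\cong N$ we can iterate. We obtain decreasing projections $p_n$ of trace $4^{-n}$ and unitaries $u_n\in p_nNp_n$ with $u_0=u$, such that $(u_n)_n$ and $(u_{n+1}+p_n-p_{n+1})_n$ have the same class in $K_1(\prod_np_nNp_n)$. The $p_n$ are equivalent to orthogonal projections in $M_2(N)$, and bounded block diagonal series converge there in $\|\cdot\|_2$. So does the series of partial isometries which shifts the blocks. Hence $[\bigoplus_{n\ge0}u_n]=[\bigoplus_{n\ge1}u_n]$ in $K_1(N)$, that is, $[u]=0$. The same argument applies to $M_n(N)$.
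\end{proof}

We turn to sheaves of $KU$-module spectra on $X$, and write $[\sG,\sE]$ for homotopy classes of maps and $\pi_i\sG$ for homotopy sheaves. By \cite[Thm.~7.3.4.9]{Lur} a sheaf can be specified by its values on compact sets, subject to the Mayer-Vietoris property and continuity along compact neighborhoods. Let $\mathbf K$ be the K-theory functor from $C^*$-algebras to $KU$-modules, see \cite{BLP}. Every $C_0(X)$-algebra $N$ then defines a sheaf
\[
\sK_N(K)=\mathbf K(N(K)),\qquad \sK_N(U)=\operatorname{holim}_{K\subset U}\sK_N(K).
\]
The stalk of $\pi_i\sK_N$ at $x$ is $K_i(N(x))$. The functor $N\mapsto\sK_N$ is homotopy invariant, stable and exact, and it preserves inductive limits. So it factors through $E_X$ \cite{PT}, \cite{DM}. The relation of $E_X$ to sheaves is studied systematically by Bunke \cite{Bun}. We give a direct proof of the statement that we need.

\begin{proposition}\label{prop:UCT}
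Let $A$ be a separable nuclear $C_0(X)$-algebra such that $A(U)$ satisfies the UCT for all open $U$. Then $E_X(A,N)\to[\sK_A,\sK_N]$ is bijective for every $C_0(X)$-algebra $N$.
\end{proposition}

\begin{proof}
Let $\mathscr B$ be the class of separable $C_0(X)$-algebras for which the conclusion holds. It is closed under $E_X$-equivalence, suspension and countable sums, and has the two-out-of-three property for extensions. Mapping telescopes show that it is closed under inductive limits.

We first show that $C_0(U)\in\mathscr B$. The sections of the constant sheaf $KU$ over a compact set $K$ form the spectrum $\mathbf K(C(K))$, as one sees for finite complexes and then by passing to inverse limits. So $\sK_{C_0(U)}$ is the constant sheaf on $U$ extended by zero, and $[\sK_{C_0(U)},\sK_N]=\pi_0(\sK_N(U))$. Exhaust $U$ by open sets $U_n$ with compact closures $K_n\subset U_{n+1}$. Since $E_X(C(K_n),N(K_n))=K_0(N(K_n))$, restriction factors as
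\[
E_X(C_0(U_{n+1}),N)\to K_0(N(K_n))\to E_X(C_0(U_n),N).
\]
The maps of the tower $\pi_0(\sK_N(U_n))$ factor compatibly through the same groups. The two towers therefore have the same $\varprojlim$ and $\varprojlim^1$, also after suspending $N$, and the Milnor sequences give $C_0(U)\in\mathscr B$.

By the UCT it follows that $A(V)\otimes C_0(U)\in\mathscr B$ for all open $U$ and $V$, where $C_0(X)$ acts on the second factor. These are the ideals of $R=A\otimes C_0(X)$ over the open rectangles in $X\times X$. By Mayer-Vietoris and inductive limits, $R(W)\in\mathscr B$ for all open $W\subset X\times X$. Hence $\mathscr B$ contains the restriction of $R$ to the diagonal, which is $A$.
\end{proof}

Say that a sheaf of $KU$-modules $\sE$ has \emph{type $V$}, for a sheaf of abelian groups $V$, if $\pi_0(\sE(U))=V(U)$ and $\pi_1(\sE(U))=0$, naturally in the open set $U$.

\begin{lemma}\label{lem:type}
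Let $V$ be a sheaf of modules over the continuous real functions and let $\sE$ have type $V$. For every sheaf of $KU$-modules $\sG$ there is an exact sequence
\[
0\to\Ext^1(\pi_1\sG,V)\to[\sG,\sE]\to\Hom(\pi_0\sG,V)\to0,
\]
where $\Hom$ and $\Ext^1$ are taken in sheaves of abelian groups.
\end{lemma}

\begin{proof}
Embed $V$ in an injective sheaf $W^0$ of $\Q$-vector spaces. Since $H^1(U,V)=0$ for all open $U$, the quotient $W^1$ has sections $W^0(U)/V(U)$ and is flabby. The subsheaves of $\Q$-vector spaces of $\Q_U$ are the $\Q_{U'}$ with $U'\subset U$ open, so $W^1$ is injective by Baer's criterion. By Brown representability, $\sG\mapsto\Hom(\pi_0\sG,W^i)$ is represented by a sheaf $\sE^i$, which has type $W^i$. The inclusion $V\to W^0$ gives a map $\sE\to\sE^0$. Its cofiber has type $W^1$, and the resulting map from the cofiber to $\sE^1$ is an equivalence on every open set. Now apply $[\sG,-]$ to $\sE\to\sE^0\to\sE^1$.
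\end{proof}

In particular a map between two such sheaves is determined up to homotopy by its effect on $\pi_0$, which can be prescribed. We write $KU(V)$ for the sheaf of type $V$. An isomorphism $\gamma$ over $X$ induces an equivalence $\gamma^*\colon KU(\Aff_A)\to KU(\Aff_B)$.

The restriction maps between the groups of germs in Lemma~\ref{lem:Ktr} are surjective. Hence $\sK_{A_0^\tr}$ has type $\Aff_A$, and $\iota_A$ induces a homotopy class
\[
\rho_A\colon\sK_A\to KU(\Aff_A).
\]
It does not depend on the core. Indeed, two cores $\overline{aAa}$ and $\overline{a'Aa'}$ embed in the core of $M_2(A)$ generated by $a\oplus a'$, and these embeddings extend to trace preserving maps of the completions. If $A$ is not stable we put $\rho_A=\rho_{A\otimes\K}$.

We say that $\kappa\in KK_X(A,B)$ and $\gamma$ are \emph{fiberwise compatible} if
\[
\tau(\kappa_x(g))=\gamma(\tau)(g)\qquad\text{for all }x\in X,\ g\in K_0(A(x)),\ \tau\in T_{\{x\}}(B).
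\]
As extreme traces factor through fibers, this means that $\rho_B\kappa_*-\gamma^*\rho_A$ vanishes on $\pi_0$. By Lemma~\ref{lem:type} this difference is then an element
\[
o(\kappa,\gamma)\in\Ext^1(\pi_1\sK_A,\Aff_B).
\]

\begin{theorem}\label{thm:main}
Let $A,B\in\sF(X)$ be stable fields whose ideals satisfy the UCT. Every equivalence $\sK_A\to\sK_B$ is induced by a unique invertible $\kappa\in KK_X(A,B)$. For such $\kappa$ and an isomorphism $\gamma\colon T(B)\to T(A)$ over $X$, the following are equivalent:
\begin{itemize}
\item[(1)] Some isomorphism of fields $A\to B$ induces $\kappa$ and $\gamma$.
\item[(2)] There are cores $A_0$, $B_0$ and an isomorphism $\theta\colon A_0^\tr\to B_0^\tr$ inducing $\gamma$ such that $\theta\iota_A=\iota_B\kappa$ in $KK_X(A,B_0^\tr)$.
\item[(3)] The maps $\rho_B\kappa_*$ and $\gamma^*\rho_A$ are homotopic.
\item[(4)] $\kappa$ and $\gamma$ are fiberwise compatible and $o(\kappa,\gamma)=0$.
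\end{itemize}
Thus $(\sK_A,T(A),\rho_A)$ is a complete invariant. For invertible $\kappa$, the equivalence of \textup{(1)} and \textup{(2)} holds without the UCT.
\end{theorem}

\begin{proof}
The first assertion follows from Proposition~\ref{prop:UCT} and (K1), and (3) $\Leftrightarrow$ (4) is the definition of $o(\kappa,\gamma)$. For (1) $\Rightarrow$ (2), let $B_0$ be the image of $A_0$.

(2) $\Leftrightarrow$ (3) By Lemma~\ref{lem:cores} an isomorphism $\theta$ inducing $\gamma$ exists. By Lemma~\ref{lem:type} any such $\theta$ induces $\gamma^*$ on K-theory sheaves. So (3) says that $\theta\iota_A$ and $\iota_B\kappa$ induce the same map of sheaves. By Proposition~\ref{prop:UCT} this happens exactly when they are equal.

The implication (2) $\Rightarrow$ (1) is proved in the next three sections, where the UCT is not used.
\end{proof}

\begin{corollary}\label{cor:unital}
Let $A,B\in\sF(X)$ be unital fields whose ideals satisfy the UCT, and let $\kappa$, $\gamma$ be as in the theorem. Then $(\kappa,\gamma)$ is induced by an isomorphism $A\to B$ if and only if \textup{(3)} holds and $\kappa_*[1_A]=[1_B]$.
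\end{corollary}

\begin{proof}
Apply the theorem to $A\otimes\K$ and $B\otimes\K$. Full projections with the same $K_0$-class over a unital $\ZZ$-stable algebra are equivalent \cite{Jia}, so the isomorphism can be cut down to the corners $A$ and $B$.
\end{proof}

\section{Absorbing extensions of continuous fields}

In this section $0\to I\to E\xrightarrow{q}A\to0$ is an extension of separable $C_0(X)$-algebras, where $A$ is a nuclear continuous field with nonzero non-unital fibers. Let $\lambda\colon E\to\M(I)$ be the canonical map. For $e\in E_+$ the set $U_e=\{x:q(e)(x)\ne0\}$ is open. We assume that the extension is \emph{purely large over $X$}, by which we mean that
\begin{equation}\label{eq:PL}
b\precsim e\qquad\text{for all } e\in E_+\text{ and } b\in I(U_e)_+,
\end{equation}
where $\precsim$ is Cuntz subequivalence.

\begin{lemma}\label{lem:compress}
Let $\psi\colon A^\dagger\to I$ be completely positive and $C_0(X)$-linear on $A$. For every finite $G\subset E^\dagger$ and $\varepsilon>0$ there is $v\in I$ with $\|v^*ev-\psi(q(e))\|<4\varepsilon$ for $e\in G$.
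\end{lemma}

\begin{proof}
We may assume $G=G^*$. Fix $x\in X$. The induced map $A(x)^\dagger\to I(x)$ approximately factors through a matrix algebra. Apply the Krein-Milman theorem to the first factor and take the square root of the Choi matrix of the second. We find a map
\[
\psi^x(e)=\sum_l\sum_{i,j}\omega_l(e_{li}^*\,e\,e_{lj})\,b_{li}^*b_{lj}
\]
with $\|(\psi^x(e)-\psi(q(e)))(x)\|<\varepsilon$ for $e\in G$. Here the sums are finite, $e_{li}\in E^\dagger$, $b_{li}\in I$, and the $\omega_l$ are pure states of $E^\dagger$ that factor through $A(x)^\dagger$. The inequality persists on an open neighborhood $U_x$ of $x$.

Choose $\delta>0$ with $2\delta^{1/2}\sum_l(\sum_i\|b_{li}\|)^2<\varepsilon$. The kernel of a pure state is $L+L^*$, where $L$ is its left kernel \cite[3.13.6]{Ped}. So for $e\in G$ we can write
\[
e_{li}^*ee_{lj}-\omega_l(e_{li}^*ee_{lj})1=n+n'^*
\]
with $n,n'$ in the left kernel of $\omega_l$. Let $m_l$ be the sum of the elements $n^*n+n'^*n'$ over all $e,i,j$. Then $\omega_l(m_l)=0$, and every contraction $w$ with $\|w^*m_lw\|\le\delta$ satisfies
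\begin{equation}\label{eq:excise}
\|w^*e_{li}^*ee_{lj}w-\omega_l(e_{li}^*ee_{lj})w^*w\|\le2\delta^{1/2}\qquad(e\in G).
\end{equation}
Let $k\in E$ be strictly positive and put $g_l=(\delta-m_l)_+k(\delta-m_l)_+$. The image of $(\delta-m_l)_+$ in $A(x)^\dagger$ is nonzero and $A(x)$ is an essential ideal there. So $x\in U_{g_l}$, and we shrink $U_x$ to lie in all the sets $U_{g_l}$.

Replacing $m_l$ by $m_l+dd^*$ with $d\in I$ does not change $q(g_l)$. Hence for each positive contraction $c\in I(U_x)$, condition \eqref{eq:PL} gives a contraction $w\in I$ with $w^*w$ as close to $c$ as we wish and $\|w^*(m_l+dd^*)w\|\le\delta$. Since $d$ is arbitrary and can be rescaled, we can also make $w^*y$ arbitrarily small for finitely many given $y\in I$. Note that $U_x$ does not depend on these $y$.

Choose a compact set outside which $\|\psi(q(e))(\cdot)\|<\varepsilon$ for $e\in G$. Choose finitely many points $x$ and functions $h_x\in C_c(U_x)_+$ whose sum is at most $1$ and equals $1$ on this set. For the pairs $(x,l)$, taken one after another, define
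\[
v_{xl}=\sum_je_{lj}\,w_{xl}\,h_x^{1/2}b_{lj},
\]
using the data attached to $x$. We choose $w_{xl}$ so that \eqref{eq:excise} holds, $w_{xl}^*w_{xl}$ acts almost as a unit on the elements $h_x^{1/2}b_{lj}$, and $v_{xl}^*ev_{x'l'}$ is almost zero for $e\in G$ and all earlier pairs $(x',l')$. Put $v=\sum v_{xl}$. Up to an error which is as small as we wish,
\[
v^*ev=\sum_xh_x\big(\psi^x(e)+r_x(e)\big),\qquad\|r_x(e)\|<\varepsilon.
\]
In every fiber the right hand side is within $3\varepsilon$ of $\psi(q(e))$.
\end{proof}

\begin{proposition}\label{prop:absorb}
The ideal $I$ is stable. For every homomorphism $\eta\colon A\to\M(I)$ there is a norm continuous path of unitaries $u_t\colon I\to I\oplus I$ such that, for all $e\in E$, the difference $u_t^*(\lambda(e)\oplus\eta(q(e)))u_t-\lambda(e)$ lies in $I$ and tends to $0$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Given $c\in I_+$, apply Lemma~\ref{lem:compress} to the map which vanishes on $A$ and sends $1$ to $c$, with $G=\{1,c^2\}$. We get $v$ with $v^*v\approx c$ and $cv\approx0$. So $I$ is stable by \cite[Thm.~2.1, Prop.~2.2]{HR}.

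Regard the infinite repeat $\eta^\infty$ as a unital map $A^\dagger\to\M(I)$. For each $k\in I$ the lemma gives a bounded sequence $v_n\in I$ with $v_n^*ev_n\to k^*\eta^\infty(q(e))k$ for all $e\in E^\dagger$. In particular $v_n^*d\to0$ for $d\in I$. This is the hypothesis of the Weyl-von Neumann theorem \cite[Thm.~2.13]{DE2}, which yields a sequence of unitaries with the stated properties for $\eta^\infty$. By \cite[Lemma~2.3]{DE1}, a sequence for $\eta^\infty$ yields a path for $\eta$.
\end{proof}

A \emph{section} is a homomorphism $\sigma\colon A\to E$ with $q\sigma=\id_A$. Part (ii) below adapts the $\ZZ$-stable uniqueness argument of \cite[\S5.4]{CGSTW}.

\begin{theorem}\label{thm:sections}
\begin{itemize}
\item[(i)] Every $s\in KK_X(A,E)$ with $q_*s=1_A$ is the class of a section.
\item[(ii)] If two sections $\sigma,\sigma'$ have the same class, there is a continuous path of unitaries $u_t\in1+I\otimes\ZZ$ with $u_t(\sigma(a)\otimes1)u_t^*\to\sigma'(a)\otimes1$ for all $a\in A$.
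\end{itemize}
\end{theorem}

\begin{proof}
Sections correspond to lifts $A\to\M(I)$ of the Busby map. If a section exists, then $KK_X(A,I)\to KK_X(A,E)$ is injective, and it sends $[\lambda\sigma,\lambda\sigma']$ to $[\sigma]-[\sigma']$.

(i) The class of the extension is the boundary of $1_A=q_*s$, so it is zero. By (K2) and Proposition~\ref{prop:absorb} there is a section $\sigma_0$. Put $\phi=\lambda\sigma_0$ and write $s-[\sigma_0]$ as the image of $[\eta_+,\eta_-]\in KK_X(A,I)$. Let $u_t$ be the path given by Proposition~\ref{prop:absorb} for $\eta_-$ and put $\phi_\pm=u_0^*(\phi\oplus\eta_\pm)u_0$. Both maps agree with $\phi$ modulo $I$, and the path shows that $[\phi_-,\phi]=0$. Hence $[\phi_+,\phi]=[\eta_+,\eta_-]$, and the section defined by $\phi_+$ has class $s$.

(ii) Put $\phi=\lambda\sigma$ and $\phi'=\lambda\sigma'$. Each absorbs the other, so there is a path of unitaries $u_t\in\M(I)$ such that $u_t\phi(a)u_t^*-\phi'(a)$ lies in $I$ and tends to $0$. With $u=u_0$, the Kasparov cycle $(\phi,\phi,u)$ has class $[\phi',\phi]=0$.

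For a representation $\pi$ of $A$ on a Hilbert $I$-module, let $D_\pi$ be the commutant of $\pi(A)$ in the Calkin algebra of the module, and let $N_\pi\subset D_\pi$ be the two-sided annihilator of $\pi(A)$. We claim that $[u]=0$ in $K_1(D_\phi)$.

By (K2) there is a degenerate cycle $(\eta_0,\eta_1,v)$ such that $u\oplus v$ is operator homotopic to the operator $v'$ of a degenerate cycle. Put $\pi=\phi\oplus\eta_0$ and $w=(1\oplus v^*)v'$. Then $u\oplus1$ is homotopic to $w$ through unitaries of $D_\pi/N_\pi$. The operator $w$ commutes exactly with $\pi(A)$, and $w^*w-1$ and $ww^*-1$ annihilate $\pi(A)$ exactly. So the infinite repeat of $w$ is a unitary in $D_{\pi^\infty}/N_{\pi^\infty}$, and an Eilenberg swindle gives $[u\oplus1]=0$ in $K_1(D_{\pi^\infty}/N_{\pi^\infty})$. Since $\phi$ absorbs $\pi^\infty$, the algebra $D_\phi$ is a full corner of $D_{\pi^\infty}$. Hence $[u]=0$ in $K_1(D_\phi/N_\phi)$, and $[u]$ comes from $K_1(N_\phi)$. Since $\phi$ absorbs the zero map, $N_\phi$ is a full hereditary subalgebra of $\M(I)/I$, so $K_1(N_\phi)\to K_1(\M(I)/I)$ is injective. But $[u]$ vanishes in the latter group because $K_1(\M(I))=0$. This proves the claim.

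Unital $\ZZ$-stable algebras are $K_1$-injective \cite{Jia}, so $u\otimes1$ is connected to $1$ in the unitary group of $D_\phi\otimes\ZZ$. Lift this homotopy to $\M(I)\otimes\ZZ$ and join it to $u_t\otimes1$. We get a path of unitaries which starts in $1+I\otimes\ZZ$, commutes with $\phi(A)\otimes1$ modulo $I\otimes\ZZ$, and asymptotically conjugates $\phi\otimes1$ to $\phi'\otimes1$. Any such path can be replaced by one in $1+I\otimes\ZZ$, see \cite[proof of Prop.~3.6]{DE1} or \cite[\S5.4]{CGSTW}.
\end{proof}

\section{Continuous fields with finite fibers}

In this section $F=X$. To lighten the notation, $A$ and $B$ denote \emph{cores} of stable fields in $\sF(X)$. Put
\[
B_\flat=C_b([0,\infty),B)/C_0([0,\infty),B),\qquad P=C_0(X)B_\flat,
\]
and let $J_B\subset P$ be the ideal of paths with $\|b_t\|_2\to0$. We regard $B$ as the subalgebra of constant paths in $P$, and $B^\tr$ as a subalgebra of $P/J_B$ by means of $\|\cdot\|_2$-convergent paths. A \emph{reparametrization} is a proper continuous map $r\colon[0,\infty)\to[0,\infty)$. It acts on $P$ and $J_B$, and it fixes both $B\subset P$ and $B^\tr\subset P/J_B$ pointwise.

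For $\phi,\phi'\colon A\to P$ we write $\phi\sim\phi'$ if $\Ad(w)\phi=\phi'$ for a continuous path $w$ of unitaries in $B^\dagger$. For maps into $B$ this is asymptotic unitary equivalence. There is an asymptotically central path of unital endomorphisms of $\ZZ$ \cite{DW1}. Running through it fast enough, we get for each separable subalgebra $S\subset P$ a unital copy of $\ZZ$ in $\M(B)_\flat$ that commutes with $S$. This gives a homomorphism
\begin{equation}\label{eq:Z}
S\otimes\ZZ\to P
\end{equation}
which sends $b\otimes1$ to $b$ and maps $(S\cap J_B)\otimes\ZZ$ into $J_B$.

Call $\theta\colon A\to B^\tr$ \emph{admissible} if $\tau\mapsto\tau\circ\theta$ is an isomorphism $T(B)\to T(A)$ over $X$. Pulling back $P\to P/J_B$ along $\theta$ gives an extension
\[
0\to J_B\to E_\theta\to A\to0,\qquad E_\theta\subset P\oplus A.
\]

\begin{lemma}\label{lem:PL}
If $\theta$ is admissible, then every separable subset of $E_\theta$ lies in a separable $C_0(X)$-subalgebra which is a purely large extension of $A$ over $X$.
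\end{lemma}

\begin{proof}
We first verify \eqref{eq:PL} in $E_\theta$. Let $e=(p,a)$ and $b\in J_B$ be positive contractions. We may assume that all $b_t$ are supported in a fixed compact subset of $U_e$. Let $K\subset U_e$ be a compact neighborhood of this set. The tracial states of $B(K)$ form a compact set on which $\tau\mapsto\tau(\theta(a))$ is strictly positive. So there is $c>0$ with $\tau(p_t)\ge2c$ for all these $\tau$ and all large $t$, while $\tau(b_t)\to0$ uniformly.

Fix $\varepsilon>0$ and consider $R_n=C([n-1,n+1],B(K))$ for large $n$. Its densely defined traces are bounded, and its extreme tracial states factor through point evaluations. Hence $(p-c)_+$ is full in $R_n$, and
\[
d_\tau((b-\varepsilon)_+)\le c/4,\qquad d_\tau((p-c)_+)\ge c
\]
for all tracial states $\tau$ of $R_n$. Nuclear $\ZZ$-stable algebras have strict comparison by traces \cite[\S4]{Ro2}, \cite[Prop.~6.2]{ERS}. So $(b-\varepsilon)_+\otimes1_3\precsim(p-c)_+$ over $R_n$. It follows that there is a row $y_n\in M_{1,3}(R_n)$ with
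\[
\|y_n\|\le c^{-1/2},\qquad y_n^*py_n=(b-2\varepsilon)_+\otimes1_3.
\]
After multiplying by a cut-off function on $X$ we may regard the entries of $y_n$ as paths in $B$. Let $(h_n)$ be a partition of unity on $[0,\infty)$ subordinate to the intervals. The sums of the $h_n^{1/2}y_n$ over even $n$ and over odd $n$ are bounded paths. They show that $3[(b-2\varepsilon)_+]\le2[p]$ in the Cuntz semigroup of a separable subalgebra $S\subset P$. The Cuntz semigroup of $S\otimes\ZZ$ is almost unperforated \cite[Thm.~4.5]{Ro2}, so \eqref{eq:Z} gives $(b-2\varepsilon)_+\precsim p$ in $P$. The implementing elements can be taken in the ideal $J_B$. Hence $b\precsim e$ in $E_\theta$.

In a separable subextension it is enough to check the countably many relations $fb_j\precsim(e_i-\delta)_+$. Here $e_i$ and $b_j$ run through dense sequences of positive elements of the algebra and of the ideal, $\delta>0$ is rational, and $f$ runs through a countable dense subset of $C_0(U_{(e_i-\delta)_+})_+$. Start with a separable $C_0(X)$-subalgebra that contains the given set and maps onto $A$. Adjoin elements implementing these relations, repeat countably often, and take the closure of the union.
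\end{proof}

Part (iii) of the next proposition uses an argument of Phillips \cite[\S1.3]{Phi}.

\begin{proposition}\label{prop:lifts}
Let $\theta\colon A\to B^\tr$ be admissible.
\begin{itemize}
\item[(i)] Every $s\in KK_X(A,E_\theta)$ lying over $1_A$ is the class of $(\phi,\id_A)$ for some lift $\phi\colon A\to P$ of $\theta$.
\item[(ii)] If $\phi,\phi'$ are lifts of $\theta$ with $[\phi,\phi']=0$ in $KK_X(A,J_B)$, then $\phi\sim\phi'$.
\item[(iii)] If the class $s$ in \textup{(i)} is fixed by all reparametrizations, then $\phi\sim\psi$ for a homomorphism $\psi\colon A\to B$, and $\tau\circ\psi=\tau\circ\theta$ for all $\tau\in T(B)$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (i) follows from Lemma~\ref{lem:PL} and Theorem~\ref{thm:sections}. In (ii), the same results and \eqref{eq:Z} give a path of unitaries $u_\nu\in1+J_B$ with $\Ad(u_\nu)\phi\to\phi'$. Lift it to a continuous path in $C_b([0,\infty),B^\dagger)$, written $u_{\nu,t}$. If $\nu(t)\to\infty$ slowly enough, then $t\mapsto u_{\nu(t),t}$ is asymptotically unitary and conjugates $\phi$ to $\phi'$. Its polar part, for large $t$, is the required path.

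(iii) By (ii) we have $\phi\sim r\phi$ for every reparametrization $r$. Represent $\phi(a)$ by a path $\phi_t(a)$. We claim that for finite $G\subset A$ and $\varepsilon>0$ there is $T$ with the following property. On each compact interval $[t',t'']$ with $t'\ge T$ there is a unitary path $u_t\in B^\dagger$ with $u_{t'}=1$ and $\|u_t\phi_t(a)u_t^*-\phi_{t'}(a)\|<\varepsilon$ for $a\in G$.

If not, the property fails on disjoint intervals $[t_n',t_n'']$ tending to infinity. Choose $r$ equal to $t_n'$ on the $n$th interval, and $w$ with $\Ad(w)\phi=r\phi$. Then $u_t=w_{t_n'}^*w_t$ works for large $n$, a contradiction.

Now take increasing finite sets $G_n$ with dense union, $\varepsilon_n=2^{-n}$, and corresponding $T_n\uparrow\infty$. Let $u^{(n)}$ be the path for $[T_n,T_{n+1}]$ and define $w_t=w_{T_n}u^{(n)}_t$ on this interval. Then $w_t\phi_t(a)w_t^*$ converges for $a\in\bigcup G_n$. So $\psi=\Ad(w)\phi$ takes values in $B$. Finally $\tau(\psi(a))=\lim\tau(\phi_t(a))=\tau(\theta(a))$.
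\end{proof}

\begin{proposition}\label{prop:exist}
Let $\theta\colon A\to B^\tr$ be admissible and let $\kappa\in KK_X(A,B)$ satisfy $\iota_B\kappa=[\theta]$. Then there is $\psi\colon A\to B$ with $[\psi]=\kappa$ and $\tau\circ\psi=\tau\circ\theta$ for all $\tau\in T(B)$.
\end{proposition}

\begin{proof}
Consider the homotopy pullback
\[
H=\{(b,f,a)\in B\oplus C([0,1],B^\tr)\oplus A: f(0)=b,\ f(1)=\theta(a)\}.
\]
It is an extension of $B\oplus A$ by the suspension of $B^\tr$, and the boundary of $(\kappa,1_A)$ is $\pm(\iota_B\kappa-[\theta])=0$. So $(\kappa,1_A)$ lifts to some $s_0\in KK_X(A,H)$.

Define $H'$ in the same way, with $P\to P/J_B$ in place of $B\to B^\tr$. Constant functions $f$ give a map $E_\theta\to H'$. By (K1) it is an isomorphism on $KK_X(A,-)$, since the quotient of the mapping cone of $P\to P/J_B$ by $J_B$ is contractible. Let $s\in KK_X(A,E_\theta)$ correspond to the image of $s_0$ under $H\to H'$. Reparametrizations act compatibly on $E_\theta$ and $H'$, and they fix $H$ pointwise. Hence they fix $s$.

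Proposition~\ref{prop:lifts} now gives $\psi\colon A\to B$ with the required traces, such that $[\psi]$ and $\kappa$ have the same image in $KK_X(A,P)$. The map $KK_X(A,B)\to KK_X(A,P)$ is injective. Indeed, if $B\subset S\subset P$ with $S$ separable, then the inclusion $S\to B_\flat$ is an asymptotic morphism, and its class in $E_X(S,B)$ is a left inverse of $B\to S$.
\end{proof}

\begin{lemma}\label{lem:d}
Let $\alpha,\beta\colon A\to B$ be admissible homomorphisms that agree on traces. There is a continuous path $w$ of unitaries in $B^\dagger$ such that $\Ad(w)\alpha=\beta$ modulo $J_B$. The class
\[
d(\alpha,\beta)=[\Ad(w)\alpha,\beta]\in KK_X(A,J_B)
\]
does not depend on $w$. It is fixed by all reparametrizations, and it vanishes if and only if $\alpha\sim\beta$.
\end{lemma}

\begin{proof}
Let $R$ be the algebra of bounded sequences in $B^+$ modulo the $\|\cdot\|_2$-null ones. By \cite[Thm.~A, Prop.~2.1]{CETW}, the maps $\alpha$ and $\beta$ are unitarily equivalent in $R$. Moreover, for every separable self-adjoint set $S\subset R$, each unitary in $R\cap S'$ has the form $e^{ih}$ with $h=h^*\in R\cap S'$.

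We can interpolate any bounded self-adjoint sequence $(h_n)$ in $B^+$ over given intervals $[t_n,t_{n+1}]$. Take a sufficiently central copy of $\ZZ$ and apply steep ramp functions to an element of it with Lebesgue spectral measure. This gives a path of positive contractions $g_t$ from $0$ to $1$ such that $\|g_t-g_t^2\|_2<1/n$, and which almost commutes with $h_n$, $h_{n+1}$ and a prescribed finite set. Put
\[
h_t=(1-g_t)^{1/2}h_n(1-g_t)^{1/2}+g_t^{1/2}h_{n+1}g_t^{1/2}.
\]
Then $e^{ih_t}-(1-g_t)e^{ih_n}-g_te^{ih_{n+1}}$ tends to $0$ in $\|\cdot\|_2$.

Applying this to a logarithm of a unitary that conjugates $\alpha$ to $\beta$ gives a path as required, but in $B^+$. To move it into $B^\dagger$, replace $h_t$ by $e_th_te_t$ for a continuous approximate unit $e_t$ of $B$ that increases fast enough.

For independence of $w$ we must show that $[\Ad(v)\alpha,\alpha]=0$ whenever the unitary path $v$ commutes with $\alpha(A)$ modulo $J_B$. Choose $t_n\to\infty$ so that the oscillation of $v$ on $[t_n,t_{n+1}]$ tends to $0$, and interpolate a logarithm of $(v_{t_n})_n$ taken in $R\cap\alpha(A)'$. We get a bounded self-adjoint path $h$ which commutes with $\alpha(A)$ modulo $J_B$ and satisfies $(v-e^{ih})P\subset J_B$. So $[\Ad(v)\alpha,\alpha]=[\Ad(e^{ih})\alpha,\alpha]$, and this vanishes by the homotopy $e^{i\nu h}$, $0\le\nu\le1$.

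A reparametrization only changes $w$, so it fixes $d(\alpha,\beta)$. If $d(\alpha,\beta)=0$, then $\alpha\sim\beta$ by Proposition~\ref{prop:lifts}(ii). Conversely, if $\alpha\sim\beta$, choose $w$ with $\Ad(w)\alpha=\beta$.
\end{proof}

We will use the intertwining argument \cite[Prop.~2.3.5]{Ro1} in the following form, obtained by concatenating paths in its proof.
\begin{itemize}
\item[(I)] Let $\psi\colon R\to R'$ be an injective homomorphism of separable $C^*$-algebras. Suppose that for all finite $G\subset R$, $G'\subset R'$ and $\varepsilon>0$ there is a unitary path $(y_t)_{t\in[0,1]}$ in $R'^\dagger$ with $y_0=1$, $\|[y_t,\psi(a)]\|<\varepsilon$ for $a\in G$, and $\operatorname{dist}(y_1^*by_1,\psi(R))<\varepsilon$ for $b\in G'$. Then $\psi$ is asymptotically unitarily equivalent to an isomorphism, by products of these unitaries.
\end{itemize}

\begin{theorem}\label{thm:finite}
Let $\kappa\in KK_X(A,B)$ be invertible. Let $\theta\colon A^\tr\to B^\tr$ be an isomorphism which induces an isomorphism $\gamma$ over $X$ and satisfies $\theta\iota_A=\iota_B\kappa$. Then some isomorphism $A\to B$ induces $\kappa$ and $\gamma$.
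\end{theorem}

\begin{proof}
Proposition~\ref{prop:exist} gives $\psi\colon A\to B$ inducing $(\kappa,\gamma)$ and $\chi_0\colon B\to A$ inducing $(\kappa^{-1},\gamma^{-1})$. We correct $\chi_0$ by the class
\[
y=d(\id_A,\chi_0\psi)\,\kappa^{-1}\in KK_X(B,J_A).
\]
In the extension attached to $\chi_0\colon B\to A^\tr$, both $y$ and the section $(\chi_0,\id_B)$ are fixed by all reparametrizations. Apply Proposition~\ref{prop:lifts} to the sum of their classes. We get a lift $\phi$ with $[\phi,\chi_0]=y$, and a homomorphism $\chi\colon B\to A$ with $\chi\sim\phi$ which induces $\gamma^{-1}$. If $w$ is the path defining $d(\id_A,\chi_0\psi)$, then
\[
[\phi\psi,\chi_0\psi]=y\kappa=[\Ad(w)\id_A,\chi_0\psi].
\]
Thus $[\phi\psi,\Ad(w)\id_A]=0$, and $\chi\psi\sim\id_A$ by Proposition~\ref{prop:lifts}(ii). It follows that
\[
d(\psi\chi,\id_B)\,\kappa=d(\psi\chi\psi,\psi)=0.
\]
Since $\kappa$ is invertible, Lemma~\ref{lem:d} gives $\psi\chi\sim\id_B$.

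Choose unitary paths with $\Ad(u_t)\chi\psi\to\id_A$ and $\Ad(v_t)\psi\chi\to\id_B$, and put $z_t=v_t\psi(u_t)^*$. Then $z_t^*bz_t-\psi(u_t\chi(b)u_t^*)\to0$ for all $b\in B$. So $z_t$ asymptotically commutes with $\psi(A)$, and $\operatorname{dist}(z_t^*bz_t,\psi(A))\to0$. The path $z_T^*z_t$, $T\le t\le T'$, satisfies the hypothesis of (I) if first $T$ and then $T'$ are large. Hence $\psi$ is asymptotically unitarily equivalent to an isomorphism, which also induces $\kappa$ and $\gamma$.
\end{proof}

\section{Continuous fields with fibers of both types}

For a $C^*$-algebra $R$ put $R_\infty=\ell^\infty(R)/c_0(R)$. If $I$ is an ideal in a separable algebra $R$, a quasicentral approximate unit defines a positive contraction $k\in I_\infty$ which commutes with $R$ and acts as a unit on $I$. We use $k$ as the parameter of a unitary path, a device familiar from \cite{DE1} and \cite{TW}.

\begin{lemma}\label{lem:enlarge}
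Let $I$ be an $\OO$-stable ideal in a separable $C^*$-algebra $R$. The inclusion of $R$ in $R'=R\otimes1+I\otimes\OO$ is asymptotically unitarily equivalent to an isomorphism, by unitaries in $1+I\otimes\OO$.
\end{lemma}

\begin{proof}
Choose a unital embedding $\zeta\colon\OO\to\M(I)_\infty$ whose range commutes with $k$, $kR$ and $I$. The homomorphism
\[
\mu\colon C_0(0,1]\otimes\OO\otimes\OO\to(I\otimes\OO)_\infty,\qquad f\otimes x\otimes y\mapsto f(k)\zeta(x)\otimes y,
\]
has range commuting with $R\otimes1$. Let $v_t\in\OO\otimes\OO$ be a unitary path with $v_0=1$ and $v_1^*(1\otimes y)v_1\approx y\otimes1$ for $y$ in a given finite set. Let $u_t$ be the image of the function $\nu\mapsto v_{t\nu}$ under the unitization of $\mu$. Then $u_0=1$, each $u_t$ commutes with $R\otimes1$, and $u_1^*(b\otimes y)u_1\approx b\zeta(y)\otimes1$ for contractions $b\in I$. Lift $u_t$ to a unitary path in $1+\ell^\infty(I\otimes\OO)$ that starts at $1$. Its far coordinates verify the hypothesis of (I).
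\end{proof}

\begin{lemma}\label{lem:liftaut}
Let $I$ be an ideal in a separable $C^*$-algebra $R$. Let $\alpha=\lim\Ad(u_t)$ be an automorphism of $R/I$, where $u_t\in\M(R/I)$ is a norm continuous unitary path with $u_0=1$. Then $\alpha$ lifts to an automorphism of $R$ of the same form.
\end{lemma}

\begin{proof}
The map $\pi\colon\M(R)\to\M(R/I)$ is surjective. Let $G\subset R$ be finite, and suppose that a unitary path on $[0,1]$ in $\M(R/I)$ starts at $1$ and has commutators of norm less than $\varepsilon$ with $\pi(G)$. We claim that it has a lift with the same properties relative to $G$.

Take any unitary lift $v_t$ with $v_0=1$. Let $S=C^*(G,v_t:t\in[0,1])$ and $L=S\cap\ker\pi$, and let $k\in L_\infty$ be as above. The homomorphism $C([0,1],S)\to S_\infty$, $f\otimes a\mapsto f(1-k)a$, vanishes on $C_0((0,1],L)$. Let $w_t$ be the image of $\nu\mapsto v_{t\nu}$. The function $\nu\mapsto[v_{t\nu},a]$ vanishes at $0$, so $\|[w_t,a]\|\le\sup_\nu\|\pi([v_\nu,a])\|<\varepsilon$ for $a\in G$. Also $w_tv_t^*$ is a unitary path in $1+L_\infty$ that starts at $1$. Lift it to $1+\ell^\infty(L)$, take a far coordinate and multiply by $v_t$. This proves the claim.

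Let $(a_j)$ be dense in $R$. Choose $t_n\uparrow\infty$ such that, for $t\ge t_n$ and $j\le n$, the maps $\Ad(u_t)$ and $\Ad(u_t^*)$ are within $2^{-n-2}$ of $\alpha$ and $\alpha^{-1}$ at $\pi(a_j)$. Lift $u$ on $[0,t_1]$ to a path $W$ with $W_0=1$, and suppose that $W$ is defined up to $t_n$. By the claim, the path $u_{t_n}^*u_t$ on $[t_n,t_{n+1}]$ has a lift $y_t$ which starts at $1$ and commutes within $2^{-n}$ with $a_j$ and $W_{t_n}^*a_jW_{t_n}$ for $j\le n$. Put $W_t=W_{t_n}y_t$. Then $\Ad(W_t)$ and $\Ad(W_t^*)$ converge pointwise to mutually inverse automorphisms, and the first lifts $\alpha$.
\end{proof}

\begin{proof}[Proof of \textup{(2) $\Rightarrow$ (1)} in Theorem~\ref{thm:main}]
Restrict the identity in (2) to $F$ and apply Theorem~\ref{thm:finite} to the cores. By \cite{Bro} there are isomorphisms $A(F)\cong A_0\otimes\K$ and $B(F)\cong B_0\otimes\K$. They are implemented by unitaries of Hilbert modules, so they respect the identifications of $KK_F$-classes and traces. We obtain an isomorphism $\phi\colon A(F)\to B(F)$ which induces $\kappa|_F$ and $\gamma$.

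We use Kirchberg's theorem in the form \cite[Thm.~G]{Gab}. It says that a $KK_X$-equivalence between stable $\OO$-stable fields in $\sF(X)$ lifts to an isomorphism, unique up to asymptotic unitary equivalence by multipliers. Let $\Psi\colon A\otimes\OO\to B\otimes\OO$ be an isomorphism of class $\kappa\otimes1$. By uniqueness over $F$, the automorphism $(\phi\otimes\id)\circ(\Psi|_F)^{-1}$ is asymptotically inner. The implementing path can be taken to start at $1$, since the multiplier algebra of a separable stable algebra has a connected unitary group \cite{CH}. Lift this automorphism by Lemma~\ref{lem:liftaut} and compose it with $\Psi$. This does not change the class of $\Psi$, and now $\Psi|_F=\phi\otimes\id$.

Consequently $\Psi$ maps the preimage of $A(F)\otimes1$, namely
\[
A'=A\otimes1+A(X\setminus F)\otimes\OO,
\]
onto the corresponding algebra $B'$. By Lemmas~\ref{lem:F} and \ref{lem:enlarge} there are isomorphisms $A\cong A'$ and $B\cong B'$ which have the $KK_X$-classes of the inclusions and induce the identity over $F$. The composite $A\cong A'\cong B'\cong B$ restricts to $\phi$ over $F$, so it induces $\gamma$. Its class is $\kappa$, because $B\to B\otimes\OO$ is a $KK_X$-equivalence.
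\end{proof}

\section{The secondary characteristic class}

We first record some cases in which $KK_X$ and traces suffice.

\begin{corollary}\label{cor:vanish}
Let $A$ and $B$ be as in Theorem~\ref{thm:main}, and suppose that the sheaf $\pi_1\sK_A\otimes\Q$ is locally constant. This holds if $A$ is locally trivial or if all the groups $K_1(A(x))$ are torsion. Then every fiberwise compatible pair $(\kappa,\gamma)$ with $\kappa$ invertible is induced by an isomorphism.
\end{corollary}

\begin{proof}
Put $L=\pi_1\sK_A\otimes\Q$ and $V=\Aff_B$. The obstruction group is $\Ext^1(L,V)$, computed in sheaves of $\Q$-vector spaces. On an open set $U$ where $L$ is constant, the corresponding group is a product of copies of $H^1(U,V)=0$. Hence $\Ext^1(L,V)=H^1(X,\mathscr{H}om(L,V))$, and this vanishes because $\mathscr{H}om(L,V)$ is a fine sheaf.
\end{proof}

In the next two corollaries $X$ is compact and finite dimensional and all fields are separable. Over such a space, fields with classifiable fibers belong to $\sF(X)$ and their ideals satisfy the UCT. Moreover stable fibers give a stable field, and a $KK_X$-class between nuclear continuous fields is invertible if it is invertible on each fiber \cite{HRW}, \cite{Da2}. We will also use that the traces of a unital field whose fibers each have at most one tracial state correspond to the finite measures on $F$. The first corollary is a stably finite counterpart of Dadarlat's triviality criterion for fields of Kirchberg algebras \cite{Da1}, \cite{Da2}.

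\begin{corollary}
Let $D$ be a unital classifiable $C^*$-algebra with a unique tracial state and let $A$ be a unital continuous field over $X$ with all fibers isomorphic to $D$. Then $A$ is trivial if and only if there is $\sigma\in KK(D,A)$ with $\sigma_*[1_D]=[1_A]$ such that each $\sigma_x$ is invertible and respects the pairing of $K_0$ with the tracial state.
\end{corollary}

\begin{proof}
The class $\sigma$ extends to an invertible element of $KK_X(C(X)\otimes D,A)$. It is fiberwise compatible with the identification of both trace cones with the measures on $X$. Now apply Corollaries~\ref{cor:vanish} and \ref{cor:unital}. The converse is clear.
\end{proof}

\begin{corollary}\label{cor:ssa}
Let $A$ and $B$ be continuous fields over $X$. Suppose that each of their fibers has the form $D\otimes\K$, where $D\ne\mathbb C$ is strongly self-absorbing, satisfies the UCT, and may depend on the point. Then $\kappa\in KK_X(A,B)$ is the class of an isomorphism if and only if it induces an isomorphism of ordered groups $K_0(A(x))\to K_0(B(x))$ for every $x$.
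\end{corollary}

\begin{proof}
Necessity is clear. For the converse, recall that $K_1(D)=0$ and that $K_0(D)$ embeds in $\Q$. Either $D$ is purely infinite and $K_0(D)_+=K_0(D)$, or it has a unique tracial state and $K_0(D)_+\ne K_0(D)$ \cite{TW}. So $\kappa$ is invertible and the set $F$ is the same for both fields.

Each point of $F$ has a compact neighborhood $K$ with full projections $p\in A(K)$ and $p'\in B(K)$ such that $\kappa_*[p]=[p']$. They identify $T_K(A)$ and $T_K(B)$ with the measures on $K\cap F$, and so define $\gamma$ over $K$. Let $p_1,p_1'$ be another choice. Near any point of $F$ we have $m[p_1]=n[p]$ for some positive integers $m,n$, and hence $m[p_1']=n[p']$. So the local definitions agree, and they patch to an isomorphism over $X$ which is fiberwise compatible with $\kappa$. Corollary~\ref{cor:vanish} applies.
\end{proof}

\begin{example}\label{ex:phase}
We show that $o(\kappa,\gamma)$ cannot be left out of Theorem~\ref{thm:main}, even over $X=\mathbb N\cup\{\infty\}$. Let $D$ be the unital classifiable algebra with a unique tracial state, $K_0(D)=\Z[1_D]\cong\Z$ and $K_1(D)\cong\Z$. Let $u\in D$ be a unitary that generates $K_1(D)$. The formula $\det(e^{ih_1}\cdots e^{ih_k})=e^{i\tau(h_1+\dots+h_k)}$ defines a continuous character on the unitary group of $\ZZ$, which is invariant under automorphisms. By the existence part of \cite[Thm.~B]{CGSTW}, for each $\lambda\in\mathbb T$ there is a unital embedding $\phi_\lambda\colon D\to\ZZ$ with $\det\phi_\lambda(u)=\lambda$. Put $\lambda_n=1$ for even $n$ and $\lambda_n=\lambda$ for odd $n$, and let
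\[
A_\lambda=\{(a,(z_n))\in D\oplus\ell^\infty(\ZZ):\|z_n-\phi_{\lambda_n}(a)\|\to0\}.
\]
This is a unital field with fiber $\ZZ$ at each $n$ and fiber $D$ at $\infty$. Its traces are the measures on $X$.

The sheaf $\sK_{A_\lambda}$ is determined by its stalks and the gluing map $\mathbf K(D)\to\prod KU/\bigoplus KU$. The module $\mathbf K(D)$ is free on $[1_D]$ and $[u]$, and these are sent to $(1,1,\dots)$ and $0$ for every $\lambda$. By Proposition~\ref{prop:UCT}, any two of the fields $A_\lambda$ are therefore related by a unit preserving $KK_X$-equivalence which is fiberwise compatible with the traces.

Suppose that $A_\lambda\cong A_\mu$ as $C^*$-algebras. The isomorphism permutes the points of $\mathbb N$ and preserves the determinants there. It sends $(u,(\phi_{\lambda_n}(u)))$ to a unitary whose value at $\infty$ is $u^{\pm1}$ times a product of exponentials. Comparing the limit points of the determinants, we see that $\{1,\lambda\}$ is a rotation of $\{1,\mu^{\pm1}\}$. So $\mu=\lambda$ or $\mu=\bar\lambda$. Hence the algebras $A_{e^{it}}$, $0\le t\le\pi$, are pairwise non-isomorphic. Here $\pi_1\sK_{A_\lambda}$ is the skyscraper sheaf $\Z$ at $\infty$, and the obstruction group is the quotient of the space of all real sequences by the convergent ones.
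\end{example}

\begin{thebibliography}{99}\footnotesize

\bibitem{Bau} A. Bauval, \emph{$RKK(X)$-nucl\'earit\'e (d'apr\`es G. Skandalis)}, K-Theory 13 (1998).

\bibitem{Bla} B. Blackadar, \emph{K-theory for operator algebras}, 2nd ed., Cambridge Univ. Press, 1998.

\bibitem{Bro} L. G. Brown, \emph{Stable isomorphism of hereditary subalgebras of $C^*$-algebras}, Pacific J. Math. 71 (1977).

\bibitem{Bun} U. Bunke, \emph{$E$-theory of $X$-$C^*$-algebras and functor formalisms}, arXiv:2605.19863.

\bibitem{BLP} U. Bunke, M. Land, U. Pennig, \emph{A survey on operator $K$-theory via homotopical algebra}, arXiv:2311.17191.

\bibitem{TC} J. Carri\'on, J. Castillejos, S. Evington, J. Gabe, C. Schafhauser, A. Tikuisis, S. White, \emph{Tracially complete $C^*$-algebras}, arXiv:2310.20594.

\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis, S. White, \emph{Classifying $^*$-homomorphisms I: unital simple nuclear $C^*$-algebras}, Acta Math., to appear, arXiv:2307.06480.

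\bibitem{CETW} J. Castillejos, S. Evington, A. Tikuisis, S. White, \emph{Classifying maps into uniform tracial sequence algebras}, M\"unster J. Math. 14 (2021).

\bibitem{CH} J. Cuntz, N. Higson, \emph{Kuiper's theorem for Hilbert modules}, Contemp. Math. 62 (1987).

\bibitem{Da1} M. Dadarlat, \emph{Continuous fields of $C^*$-algebras over finite dimensional spaces}, Adv. Math. 222 (2009).

\bibitem{Da2} M. Dadarlat, \emph{Fiberwise $KK$-equivalence of continuous fields of $C^*$-algebras}, J. K-Theory 3 (2009).

\bibitem{DE1} M. Dadarlat, S. Eilers, \emph{Asymptotic unitary equivalence in $KK$-theory}, K-Theory 23 (2001).

\bibitem{DE2} M. Dadarlat, S. Eilers, \emph{On the classification of nuclear $C^*$-algebras}, Proc. London Math. Soc. 85 (2002).

\bibitem{DEN} M. Dadarlat, G. A. Elliott, Z. Niu, \emph{One-parameter continuous fields of Kirchberg algebras II}, Canad. J. Math. 63 (2011).

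\bibitem{DM} M. Dadarlat, R. Meyer, \emph{E-theory for $C^*$-algebras over topological spaces}, J. Funct. Anal. 263 (2012).

\bibitem{DP1} M. Dadarlat, U. Pennig, \emph{A Dixmier-Douady theory for strongly self-absorbing $C^*$-algebras}, J. Reine Angew. Math. 718 (2016).

\bibitem{DP2} M. Dadarlat, U. Pennig, \emph{A Dixmier-Douady theory for strongly self-absorbing $C^*$-algebras II: the Brauer group}, J. Noncommut. Geom. 9 (2015).

\bibitem{DW1} M. Dadarlat, W. Winter, \emph{On the $KK$-theory of strongly self-absorbing $C^*$-algebras}, Math. Scand. 104 (2009).

\bibitem{DW2} M. Dadarlat, W. Winter, \emph{Trivialization of $C(X)$-algebras with strongly self-absorbing fibres}, Bull. Soc. Math. France 136 (2008).

\bibitem{DD} J. Dixmier, A. Douady, \emph{Champs continus d'espaces hilbertiens et de $C^*$-alg\`ebres}, Bull. Soc. Math. France 91 (1963).

\bibitem{EGLN} G. A. Elliott, G. Gong, H. Lin, Z. Niu, \emph{On the classification of simple amenable $C^*$-algebras with finite decomposition rank, II}, arXiv:1507.03437.

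\bibitem{EK} G. A. Elliott, D. Kucerovsky, \emph{An abstract Voiculescu-Brown-Douglas-Fillmore absorption theorem}, Pacific J. Math. 198 (2001).

\bibitem{ERS} G. A. Elliott, L. Robert, L. Santiago, \emph{The cone of lower semicontinuous traces on a $C^*$-algebra}, Amer. J. Math. 133 (2011).

\bibitem{ET} S. Evington, A. Tikuisis, \emph{The real and stable rank of tracially complete $C^*$-algebras}, arXiv:2604.24206.

\bibitem{Gab} J. Gabe, \emph{Classification of $\mathcal O_\infty$-stable $C^*$-algebras}, Mem. Amer. Math. Soc. 293 (2024), arXiv:1910.06504.

\bibitem{GR} J. Gabe, E. Ruiz, \emph{Absorbing representations with respect to closed operator convex cones}, preprint, 2015.

\bibitem{GJL} G. Gong, C. Jiang, L. Li, \emph{Hausdorffified algebraic $K_1$-groups and invariants for $C^*$-algebras with the ideal property}, Ann. K-Theory 5 (2020).

\bibitem{GL} G. Gong, H. Lin, \emph{On classification of non-unital amenable simple $C^*$-algebras}, I--IV; part I is arXiv:1611.04440.

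\bibitem{GLN} G. Gong, H. Lin, Z. Niu, \emph{A classification of finite simple amenable $\mathcal Z$-stable $C^*$-algebras}, I and II, C. R. Math. Acad. Sci. Soc. R. Can. 42 (2020).

\bibitem{HRW} I. Hirshberg, M. R{\o}rdam, W. Winter, \emph{$C_0(X)$-algebras, stability and strongly self-absorbing $C^*$-algebras}, Math. Ann. 339 (2007).

\bibitem{HR} J. Hjelmborg, M. R{\o}rdam, \emph{On stability of $C^*$-algebras}, J. Funct. Anal. 155 (1998).

\bibitem{Jia} X. Jiang, \emph{Nonstable K-theory for $\mathcal Z$-stable $C^*$-algebras}, arXiv:math/9707228.

\bibitem{Kas} G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. 91 (1988).

\bibitem{Kir} E. Kirchberg, \emph{Das nicht-kommutative Michael-Auswahlprinzip und die Klassifikation nicht-einfacher Algebren}, in: $C^*$-algebras (M\"unster, 1999), Springer, 2000.

\bibitem{Lur} J. Lurie, \emph{Higher topos theory}, Princeton Univ. Press, 2009.

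\bibitem{PT} E. Park, J. Trout, \emph{Representable E-theory for $C_0(X)$-algebras}, J. Funct. Anal. 177 (2000).

\bibitem{Ped} G. K. Pedersen, \emph{$C^*$-algebras and their automorphism groups}, Academic Press, 1979.

\bibitem{Phi} N. C. Phillips, \emph{A classification theorem for nuclear purely infinite simple $C^*$-algebras}, Doc. Math. 5 (2000).

\bibitem{Ro1} M. R{\o}rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.

\bibitem{Ro2} M. R{\o}rdam, \emph{The stable and the real rank of $\mathcal Z$-absorbing $C^*$-algebras}, Internat. J. Math. 15 (2004).

\bibitem{Sch1} C. Schafhauser, \emph{Subalgebras of simple AF-algebras}, Ann. of Math. 192 (2020).

\bibitem{Sch2} C. Schafhauser, \emph{$KK$-rigidity of simple nuclear $C^*$-algebras}, arXiv:2408.02745.

\bibitem{TWW} A. Tikuisis, S. White, W. Winter, \emph{Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. 185 (2017).

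\bibitem{TW} A. Toms, W. Winter, \emph{Strongly self-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. 359 (2007).

\end{thebibliography}

\end{document}
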